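\documentclass[12pt, a4paper]{article}
\usepackage{amssymb, amsmath, amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\newcommand{\oF}{\mathfrak o}
\newcommand{\pF}{\mathfrak p}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pif}{\varpi}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\GG}{\mathbf G}
\newcommand{\BB}{\mathbf B}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\Zp}{\mathbf Z_p}
\newcommand{\Qp}{\mathbf Q_p}
\newcommand{\Fq}{\mathbf F_q}
\newcommand{\Fbar}{\overline{\mathbf F}_q}

\title{On faithful mod $p$ representations of Chevalley groups over $\oF/\pF^n$}
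\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\tableofcontents
\pagebreak

\section{Introduction}
Let $F$ be an extension of $\Qp$ of finite degree $d$, with ring of integers $\oF$, maximal ideal $\pF$ and residue field $\Fq$. Let $\GG$ be a Chevalley group scheme with irreducible root system and let $k$ be a field of characteristic $p$. This paper asks how small a faithful $k$-representation of the finite group $\GG(\oF/\pF^n)$ can be when $n$ is large. We prove that, up to a power of $n$, it obeys the same lower bound as a complex representation. For $\PGL_m$ this determines the rate of growth of the minimal dimension.

Write $h+1$ for the dual Coxeter number of $\GG$, so that $h=m-1$ for $\PGL_m$. Landazuri and Seitz \cite{ls} bounded the dimensions of representations of $\GG(\Fq)$ in characteristic different from $p$. Bardestani, Karimianpour, Mallahi-Karai and Salmasian \cite{bkms} treated complex representations for all $n$. They showed that a faithful one has dimension at least a constant times $q^{hn}$, provided that $p\ge 3$, and $p\ge 5$ in type $G_2$. Both papers count characters of a unipotent subgroup. In characteristic $p$ a unipotent subgroup has no non-trivial characters, and there are further reasons to expect much smaller representations:
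\begin{itemize}
\item[(1)] every irreducible $k$-representation of $\GG(\oF/\pF^n)$ factors through $\GG(\Fq)$;
\item[(2)] the group $\GL_m(\Fq[t]/t^n)$ has a faithful representation of dimension $mn$ over $\Fq$.
\end{itemize}
An element of order $p^{\nu}$ forces the dimension to exceed $p^{\nu-1}$, which gives a lower bound of the size $q^{n/d}$. We know of no better rate of growth in the literature, in any case with $hd>1$.

Let $\BB$ be a Borel subgroup of $\GG$, let $\theta$ be the highest root and let $u_\theta$ be the corresponding root homomorphism. Our main theorem needs only the action of $\BB$, and it places no restriction on $p$ or on the ramification of $F$.

\begin{thm}\label{main} There is a constant $c>0$, depending only on $F$ and $\GG$, with the following property. Let $n\ge 1$ and let $V$ be a $k$-representation of $\BB(\oF/\pF^n)$ on which $u_\theta(\pF^{n-1})$ acts non-trivially. Then
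$$\dim_k V\ge c\, q^{hn}\, n^{-h^2d^2}.$$
In particular, this holds for every faithful $k$-representation of $\GG(\oF/\pF^n)$.
\end{thm}

In type $A$ the exponent $h$ is the right one.

\begin{cor}\label{pgl} Fix $m\ge 2$ and let $M(n)$ be the least dimension of a faithful $k$-representation of $\PGL_m(\oF/\pF^n)$. Then
$$c\, q^{(m-1)n}\, n^{-(m-1)^2d^2}\le M(n)\le 2q^{(m-1)n}.$$
Hence $M(n)^{1/n}$ tends to $q^{m-1}$.
\end{cor}

We do not know whether the power of $n$ can be removed, and we do not claim that $h$ is optimal in the other types.

The estimate which takes the place of counting characters also applies to ideals. Let $\mm$ be the maximal ideal of the Iwasawa algebra $k[\![\oF]\!]$, a power series ring in $d$ variables on which $\oF^{\times}$ acts.

\begin{thm}\label{ideals} Let $\Gamma$ be an open subgroup of $\oF^\times$. There is a constant $c'$, depending only on $F$ and $\Gamma$, such that if a $\Gamma$-stable ideal $J$ of $k[\![\oF]\!]$ contains an element of $\mm^a\setminus \mm^{a+1}$, with $a\ge 1$, then
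$$\mm^N\subseteq J\quad\text{for all } N\ge c'a(\log 2a)^d.$$
\end{thm}

That a non-zero $\Gamma$-stable ideal contains some power of $\mm$ follows from the rigidity theorems of Chai \cite{chai} and Ardakov \cite{ard}; see also \cite{aw}. These theorems do not say which power. Theorem \ref{ideals} reproves this consequence, with a bound that is optimal up to the logarithmic factor.

Rigidity of this kind was used by Timmins \cite{tim} to rule out Iwasawa modules of canonical dimension one when $F\neq \Qp$. Zhao \cite{zhao} has determined the Gelfand--Kirillov dimension of admissible representations of $\GL_2(F)$ satisfying a Casimir condition. Such results describe the asymptotic growth of one fixed infinite-dimensional representation, with constants depending on it. They do not bound the representations of an individual finite quotient. In another direction, McNinch \cite{mcn} found the minimal faithful dimension of $\SL_2$ over Witt vectors of length two, viewed as an algebraic group.

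Both of our theorems rest on Theorem \ref{small}. It says that a power series which is small on an $\oF$-orbit in the formal torus dual to $\oF$ is almost as small on a whole ball. The difficulty is that the orbit need not look like a grid. We use the factorisation theorem of Fargues and Fontaine \cite{ff} to write a point of the torus as a product of $d$ points of a Lubin--Tate group. The orbit then lifts to a product of $d$ subsets of a disc, and Jensen's formula can be applied to one factor at a time. The product map comes from the work of Fargues \cite{far}. Breuil, Herzig, Hu, Morra and Schraen \cite{bhhms} used it, for unramified $F$, to construct $(\varphi,\oF^\times)$-modules. The abelian subgroup of $\BB$ that appears in \S\ref{last} is the one used in \cite{bkms}.

\section{Notations}\label{not}
We write $e$ for the ramification index of $F$, so that $q=p^{d/e}$. We fix a uniformiser $\pif$, an algebraic closure $\Fbar$ of $\Fq$ and a $\Zp$-basis $\epsilon_1,\ldots,\epsilon_d$ of $\oF$. For $m\ge 1$ the algebra $k[\![\oF^m]\!]$ is a power series ring in $md$ variables, namely the elements $[\epsilon_i]-1$ of the $m$ factors. The order $\ord \xi$ of an element $\xi$ is its order as a power series. Theorems \ref{main} and \ref{ideals} are unaffected by extending $k$, so we take $k$ algebraically closed.

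A \textit{test field} is an algebraically closed field $C$ containing $\Fbar$ which is complete for a non-trivial real valuation $v$. Its valuation ring is $\OO_C$, with maximal ideal $\mm_C$. The value group is divisible, hence dense in $\mathbf R$.

Let $R$ be a perfectoid algebra over a perfectoid field containing $\Fbar$, for example a test field. Let $R^{\circ\circ}$ be the set of its topologically nilpotent elements. Since $R$ is perfect, the multiplicative group $1+R^{\circ\circ}$ is a $\Qp$-vector space. Set
$$\XX(R)=\Hom_{\Zp}(\oF, 1+R^{\circ\circ})=\Hom_{\Qp}(F,1+R^{\circ\circ}).$$
We write $\XX(R)$ additively. It is an $F$-vector space, with $(bx)(b')=x(bb')$. The \textit{coordinates} $x_i=x(\epsilon_i)-1$ identify it with $(R^{\circ\circ})^d$ as a set.

For $x\in \XX(C)$ put $v(x)=\min_i v(x_i)$. This is also the minimum of $v(x(b)-1)$ over $b\in\oF$. Hence
\begin{equation}\label{val}
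v(x+y)\ge \min(v(x),v(y)),\quad v(px)=p\,v(x),\quad v(bx)\ge v(x)\quad \forall b\in \oF.
\end{equation}
On $\XX(C)^m$ we let $v$ be the minimum over the $m$ components.

A power series $g$ over $\OO_C$ in $md$ variables defines a function on $\XX(C)^m$. The coordinates of $x+y$ are $x_i+(1+x_i)y_i$. So for fixed $x$ the function $y\mapsto g(x+y)$ is again a power series over $\OO_C$, its coefficients are congruent to those of $g$ modulo $\mm_C$, and
\begin{equation}\label{lip}
v(g(x+y)-g(x))\ge v(y).
\end{equation}
If $k\subset C$, all this applies to $\xi\in k[\![\oF^m]\!]$. An automorphism $\alpha$ of $\oF^m$ acts on $k[\![\oF^m]\!]$, and $(\alpha\xi)(x)=\xi(x\circ\alpha)$.

\begin{lem}\label{order} Let $k\subset C$, $\xi\in k[\![\oF^m]\!]$, $x\in\XX(C)^m$ and $\rho>0$. If $v(\xi(x+y))\ge \beta$ whenever $v(y)\ge\rho$, then $\ord\xi\ge \beta/\rho$.
\end{lem}
\begin{proof} By density we may assume that $\rho\in v(C^\times)$, and we may assume that $\xi\neq 0$. Write $\xi(x+y)=\sum_\alpha g_\alpha y^\alpha$ in the coordinates of $y$. Some $g_\alpha$ with $|\alpha|=\ord\xi$ is a unit. The residue field of $C$ is infinite, so the minimum of $v(\xi(x+y))$ over the ball $v(y)\ge\rho$ equals $\min_\alpha(v(g_\alpha)+|\alpha|\rho)$. This is at most $\rho\ord\xi$.
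\end{proof}

\section{Key}\label{key}
This section supplies the two ingredients of the estimate: a multilinear parametrisation of $\XX(C)$, and an inequality in one variable.

Consider the Lubin--Tate formal $\oF$-module with logarithm $\sum_{i\ge 0}\pif^{-i}T^{q^i}$. It turns $R^{\circ\circ}$ into an $F$-vector space, whose operations we denote by $t\oplus t'$, $t\ominus t'$ and $[b]t$. We have $[\pif]t=t^q$. For $t,t'\in\mm_C$ it follows that
\begin{equation}\label{lt}
v([b]t)=q^{j}v(t)\quad \forall b\in\pif^j\oF^\times,\qquad v(t\ominus t')=v(t-t').
\end{equation}
The second equality holds because $T\ominus T'$ is $T-T'$ times a unit power series.

Let $B(R)$ be the ring of functions on the Fargues--Fontaine space $Y$ attached to $R$ and $F$, and let $\varphi$ be its $F$-linear $q$-Frobenius. We use two results about it.
\begin{itemize}
\item[(A)] (\cite{fs} Proposition II.2.2.) The map
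$$L: R^{\circ\circ}\rightarrow B(R)^{\varphi=\pif},\quad t\mapsto \sum_{i\in\ZZ}\pif^i[t^{q^{-i}}],$$
is an isomorphism of $F$-vector spaces, functorial in $R$. In this formula the brackets denote Teichm\"uller lifts.
\item[(B)] (\cite{ff} Th\'eor\`eme 6.2.1.) If $C$ is a test field and $j\ge1$, then the non-zero elements of $B(C)^{\varphi=\pif^j}$ are exactly the products of $j$ non-zero elements of $B(C)^{\varphi=\pif}$.
\end{itemize}

\begin{lem}\label{iota} There is an $F$-linear isomorphism $\XX(R)\cong B(R)^{\varphi=\pif^d}$, functorial in $R$.
\end{lem}
\begin{proof} Let $B_0(R)$ and $\varphi_0$ be the ring and the Frobenius attached to $\Qp$ in place of $F$. For $\Qp$ the formal group above is isomorphic to the multiplicative group, by the Artin--Hasse exponential. So (A) gives $1+R^{\circ\circ}\cong B_0(R)^{\varphi_0=p}$. The trace pairing identifies $\XX(R)$ with $(1+R^{\circ\circ})\otimes_{\Qp}F$, and hence with $(B_0(R)\otimes_{\Qp}F)^{\varphi_0\otimes 1=p}$.

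Let $F_0$ be the maximal unramified subfield of $F$ and put $f=[F_0:\Qp]$. The ring $B_0(R)\otimes_{\Qp}F$ is a product of $f$ factors, which $\varphi_0\otimes 1$ permutes cyclically. One of them is $B_0(R)\otimes_{F_0}F=B(R)$, and $(\varphi_0\otimes 1)^f$ acts on it as $\varphi$. Projecting to this factor we obtain $\XX(R)\cong B(R)^{\varphi=p^f}$.

Finally, $\pif^dp^{-f}$ is a unit of $\oF$. So there is a unit $\omega$ in the ring of integers of the completed maximal unramified extension of $F$ with $\varphi(\omega)=\pif^dp^{-f}\omega$. This ring lies in $B(R)$, and multiplication by $\omega$ carries $B(R)^{\varphi=p^f}$ onto $B(R)^{\varphi=\pif^d}$.
\end{proof}

We fix such an isomorphism and define
$$\mu:(R^{\circ\circ})^d\rightarrow \XX(R),\quad \mu(t_1,\ldots,t_d)=L(t_1)\cdots L(t_d).$$
For non-zero $u\in\mm_C$ let $\cA_u$ be the $u$-adic completion of $\OO_C[(T/u)^{1/p^\infty}]$. Its elements define functions on the disc $v(t)\ge v(u)$.

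\begin{prop}\label{mu} There is a constant $\kappa\ge 1$, depending only on $F$, such that the following hold for every test field $C$:
\begin{itemize}
\item[(i)] the map $\mu:\mm_C^d\rightarrow\XX(C)$ is $F$-multilinear and surjective;
\item[(ii)] if $g$ is a power series over $\OO_C$ in $d$ variables and all the arguments of $\mu$ but one are fixed, then $g\circ\mu$ is given on each disc $v(t)\ge v(u)$ by an element of $\cA_u$;
\item[(iii)] if $t_1,\ldots,t_d\in\mm_C$ are non-zero and $w=(v(t_1)\cdots v(t_d))^{1/d}$, then
$$\kappa^{-1}w\le v(\mu(t_1,\ldots,t_d))\le \kappa w.$$
\end{itemize}
\end{prop}
\begin{proof} Part (i) follows from (A), (B) and Lemma \ref{iota}.

For (ii), take $R=\cA_u[1/u]$. This is a perfectoid $C$-algebra, its ring of power-bounded elements is $\cA_u$, and $T\in R^{\circ\circ}$. Evaluate $\mu$ over $R$, with $T$ as the free argument. The coordinates of the result are topologically nilpotent, so substituting them in $g$ gives an element of $\cA_u$. By functoriality it defines the required function.

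The inequalities in (iii) are homogeneous in $v$, so we may assume that $v(\tau)=1$ for some $\tau\in C$. Suppose first that $1\le v(t_i)\le q$ for all $i$. Let $R$ be the completed perfection of the affinoid algebra over $\Fbar(\!(\tau)\!)$ of the region $1\le v(T_i)\le q$, $1\le i\le d$. This algebra does not depend on $C$. The coordinates $\mu_1,\ldots,\mu_d$ of $\mu(T_1,\ldots,T_d)$ lie in $R^{\circ\circ}$. Every point of the Berkovich spectrum of $R$ comes from a homomorphism to a test field which kills none of the $T_i$. By functoriality and (B), the $\mu_i$ do not all vanish at such a point. Thus $\max_i|\mu_i|$ is a continuous function from this compact space to the open interval $(0,1)$. It follows that $v(\mu(t_1,\ldots,t_d))$ lies between two positive constants which are independent of $C$ and of the $t_i$.

In general write $t_i=[\pif^{j_i}]t_i'$ with $1\le v(t_i')<q$, and put $j=\sum_i j_i$. Then $\mu(t_1,\ldots,t_d)=\pif^j\mu(t_1',\ldots,t_d')$, and $p^{j/e}\le w\le qp^{j/e}$. By \eqref{val}, multiplication by $\pif^j$ multiplies the valuation of a point of $\XX(C)$ by a factor between $p^{j/e-1}$ and $p^{j/e+1}$. This gives (iii).
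\end{proof}

The next lemma is Jensen's formula, averaged over a Lubin--Tate orbit.

\begin{lem}\label{jensen} Let $t_0,u\in\mm_C$ be non-zero, with $v(t_0)=\sigma$ and $v(u)=\sigma/2$. Let $H\in\cA_u$, let $\beta>0$ and let $N\ge 1$ be an integer. Suppose that $v(H(t))\ge\beta$ whenever $v(t-[b]t_0)\ge N\sigma$ for some $b\in\oF$. Then
$$v(H(t))\ge \frac{\beta}{1+2\log N}\quad\text{whenever } v(t)\ge\sigma.$$
\end{lem}
\begin{proof} Changing $H$ by a function whose values all have valuation at least $\beta$ affects neither the hypothesis nor the conclusion. So we may assume that $H\in\OO_C[(T/u)^{1/p^j}]$ for some $j$. Replacing $H$ by $H^{p^j}$ and $\beta$ by $p^j\beta$, we may assume that $H\in\OO_C[T/u]$. We may also assume that $H\neq 0$.

Write $H=H_0\prod_z(T-z)$ with $H_0\in C^\times$, the zeros being counted with multiplicity. Set
$$\psi(t,s)=v(H_0)+\sum_z\min(s,v(t-z)),\qquad Z(t,s)=\#\{z: v(t-z)\ge s\}.$$
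For $s\in v(C^\times)$ the number $\psi(t,s)$ is the minimum of $v(H)$ on the disc $v(T-t)\ge s$. For $s\le s'$ we have
$$\psi(t,s')=\psi(t,s)+\int_s^{s'}Z(t,r)\,dr.$$
Since $\psi(0,\sigma/2)\ge 0$, this gives
\begin{equation}\label{zeros}
\sigma Z(0,\sigma)\le 2\psi(0,\sigma).
\end{equation}

Give $\oF$ the Haar measure of total mass one, and let $r\ge\sigma$ and $z\in C$. If $b$ and $b'$ satisfy $v([b]t_0-z)\ge r$ and $v([b']t_0-z)\ge r$, then \eqref{lt} shows that $b-b'\in\pF^j$, where $j\ge 0$ is minimal with $q^j\sigma\ge r$. So the set of such $b$ has measure at most $\sigma/r$. It is empty unless $v(z)\ge\sigma$. Summing over the zeros of $H$ we get
$$\int_{\oF}Z([b]t_0,r)\,db\le Z(0,\sigma)\,\frac{\sigma}{r}.$$
For each $b\in \oF$ we have $\psi([b]t_0,\sigma)=\psi(0,\sigma)$, and $\psi([b]t_0,N\sigma)\ge\beta$ by hypothesis. We integrate over $b$ and use \eqref{zeros}:
$$\beta\le \psi(0,\sigma)+\int_\sigma^{N\sigma}Z(0,\sigma)\,\frac{\sigma}{r}\,dr\le(1+2\log N)\,\psi(0,\sigma).\qedhere$$
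\end{proof}

\section{Small values}\label{smallsec}
We now apply Lemma \ref{jensen} to each argument of $\mu$ in turn.

\begin{thm}\label{small} There is a constant $c_1\ge 2$, depending only on $F$, with the following property. Let $C$ be a test field, $g$ a power series over $\OO_C$ in $d$ variables and $x$ a non-zero point of $\XX(C)$. Let $\lambda\ge2$ and $0<\beta\le\lambda v(x)$. If $v(g(bx))\ge\beta$ for all $b\in\oF$, then
$$v(g(y))\ge\frac{\beta}{(c_1\log\lambda)^d}\quad\text{for all } y\in\XX(C)\text{ with } v(y)\ge c_1v(x).$$
\end{thm}
\begin{proof} By Proposition \ref{mu} (i) we may write $x=\mu(t_1,\ldots,t_d)$, and the $t_i$ are non-zero. Put
$$w=(v(t_1)\cdots v(t_d))^{1/d},\quad N=\lceil(\kappa^2\lambda)^d\rceil,\quad \beta_j=\beta(1+2\log N)^{-j}.$$
We claim that for $0\le j\le d$
\begin{equation}\label{claim}
v\bigl(g(b\,\mu(s_1,\ldots,s_j,t_{j+1},\ldots,t_d))\bigr)\ge\beta_j
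\end{equation}
for all $b\in\oF$ and all $s_1,\ldots,s_j\in\mm_C$ with $v(s_i)\ge v(t_i)$. For $j=0$ this is the hypothesis.

Suppose that \eqref{claim} holds for some $j<d$. Fix $s_1,\ldots,s_j$ as above and set
$$\ell(t)=\mu(s_1,\ldots,s_j,t,t_{j+2},\ldots,t_d),\quad H(t)=g(\ell(t)),\quad \sigma=v(t_{j+1}).$$
The map $\ell$ is $F$-linear, so \eqref{claim} says that $v(H([b]t_{j+1}))\ge\beta_j$ for all $b\in\oF$. Let $t$ satisfy $v(t-[b]t_{j+1})\ge N\sigma$. By \eqref{lt} we have $t=[b]t_{j+1}\oplus\delta$ with $v(\delta)\ge N\sigma$. Either $\ell(\delta)=0$, or two applications of Proposition \ref{mu} (iii) give
$$v(\ell(\delta))\ge\kappa^{-1}N^{1/d}w\ge\kappa^{-2}N^{1/d}v(x)\ge\lambda v(x)\ge\beta_j.$$
Since $\ell(t)=\ell([b]t_{j+1})+\ell(\delta)$, it follows from \eqref{lip} that $v(H(t))\ge\beta_j$. By Proposition \ref{mu} (ii) we may apply Lemma \ref{jensen} to $H$, and we find that $v(H(s))\ge\beta_{j+1}$ whenever $v(s)\ge\sigma$. As $b\,\ell(s)=\ell([b]s)$ and $v([b]s)\ge v(s)$, this proves \eqref{claim} for $j+1$.

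Now let $v(y)\ge q\kappa^2v(x)$. If $y=0$, then \eqref{claim} with $b=0$ gives $v(g(y))\ge\beta_d$. Otherwise write $y=\mu(s_1,\ldots,s_d)$. Proposition \ref{mu} (iii) gives
$$(v(s_1)\cdots v(s_d))^{1/d}\ge\kappa^{-1}v(y)\ge q\kappa\, v(x)\ge qw.$$
Moving a power of $\pif$ from one argument to another changes neither $y$ nor the product of the $v(s_i)$. So we may assume that $v(t_i)\le v(s_i)<q\,v(t_i)$ for $i\ge2$, and then $v(s_1)\ge v(t_1)$. The case $j=d$ of \eqref{claim} shows that $v(g(y))\ge\beta_d$.

It remains to choose $c_1\ge q\kappa^2$ so large that $1+2\log N\le c_1\log\lambda$ for all $\lambda\ge 2$.
\end{proof}

Some logarithmic loss is unavoidable here. Take $F=\Qp$, and let $g$ be the monic polynomial whose roots are the coordinates of the points $jx$ with $0\le j<p^r$. Then $v(g(bx))\ge r(p-1)p^{r-1}v(x)$ for all $b\in\Zp$. But on the ball $v(y)\ge c_1v(x)$ the minimum of $v(g(y))$ is at most $c_1p^rv(x)$.

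\section{Invariant ideals}\label{inv}
To pass from ideals to points we need some commutative algebra. If $J$ is an ideal of $k[\![\oF^m]\!]$, $C$ is a test field containing $k$ and $x\in\XX(C)^m$, we put
$$v_x(J)=\min_{\xi\in J}v(\xi(x)).$$

\begin{lem}\label{point} Let $J$ be a non-zero ideal of $k[\![\oF^m]\!]$ and let $\eta$ be an element outside $J$. Then there are a test field $C\supset k$ and a non-zero point $x\in\XX(C)^m$ such that
$$v(\eta(x))<md\cdot v_x(J)<\infty.$$
\end{lem}
\begin{proof} The ring $S=k[\![\oF^m]\!]$ is regular local of dimension $D=md$, with infinite residue field. By the Brian\c con--Skoda theorem of Lipman and Sathaye \cite{lipsat}, the integral closure of $J^D$ is contained in $J$. So $\eta$ is not integral over $J^D$. By the valuative criterion, \cite{hs} Theorem 6.8.3, there is a discrete valuation $v$ of the fraction field of $S$, non-negative on $S$ and positive on its maximal ideal, with $v(\eta)<Dv(J)$. Embed this valued field in a test field $C$. The map $S\rightarrow\OO_C$ is an injective local homomorphism of $k$-algebras. Hence it is evaluation at the point $x$ whose coordinates are the images of the variables.
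\end{proof}

\begin{proof}[Proof of Theorem \ref{ideals}] Let $\xi\in J$ have order $a$, and choose $r\ge 1$ with $1+p^r\oF\subseteq\Gamma$. Suppose that there is an element $\eta\in\mm^N\setminus J$. We have to bound $N$. Put $\lambda=N/(dp^r)$; we may assume that $\lambda\ge2$.

Take $x$ as in Lemma \ref{point}, and set $x'=p^rx$. Since $v(\eta(x))\ge Nv(x)$, we have $v_x(J)\ge\lambda v(x')$. The ideal $J$ is $\Gamma$-stable, so
$$v(\xi(x+bx'))=v(\xi((1+p^rb)x))\ge\lambda v(x'),\quad\forall b\in\oF.$$
Apply Theorem \ref{small} to the series $y\mapsto\xi(x+y)$ and the point $x'$. Together with Lemma \ref{order} it gives
$$a\ge\frac{\lambda}{c_1(c_1\log\lambda)^d}.$$
This implies first that $\lambda=O(a^2)$, and then that $\lambda=O(a(\log 2a)^d)$, with implied constants depending only on $F$.
\end{proof}

\section{Faithful representations}\label{last}
We shall show that the annihilator of $V$ in the Iwasawa algebra of a suitable abelian group contains no element of small order. The following lemma turns this into a bound on $\dim_kV$. Its first step is the maximal rank argument of Flanders \cite{fl}.

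\begin{lem}\label{generic} Let $S$ be a power series ring over $k$ in $D$ variables and let $V$ be a non-zero $S$-module of finite dimension over $k$. If every element of $\Ann V$ has order at least $a>0$, then
$$\dim_kV\ge\frac{(a/2)^D}{D!}.$$
\end{lem}
\begin{proof} Choose $w\in V$ such that $\dim_kSw$ is as large as possible, and let $\xi_1w,\ldots,\xi_jw$ be a basis of $Sw$. Let $\xi\in\Ann w$. We claim that $\xi V\subseteq Sw$.

Suppose that $\xi w'\notin Sw$ for some $w'\in V$. The vectors
$$\xi_1(w+\varepsilon w'),\ \ldots,\ \xi_j(w+\varepsilon w'),\ \xi w'$$
are linearly independent for $\varepsilon=0$. Since $k$ is infinite, they are also independent for some $\varepsilon\in k^\times$. But $\xi w'=\varepsilon^{-1}\xi(w+\varepsilon w')$, so they all lie in $S(w+\varepsilon w')$. This contradicts the choice of $w$, and the claim follows.

As $S$ is commutative, $\xi^2V\subseteq S\xi w=0$. Hence every element of $\Ann w$ has order at least $a'=\lceil a/2\rceil$. Counting monomials of degree less than $a'$, we get
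$$\dim_kV\ge\dim_kS/\Ann w\ge\binom{a'+D-1}{D}\ge\frac{(a/2)^D}{D!}.\qedhere$$
\end{proof}

Write $u_\alpha$ for the root homomorphism attached to a root $\alpha$. We recall some standard facts, for which see \cite{bkms} \S\S4--5. The only root $\alpha$ with $\langle\alpha,\theta^\vee\rangle\ge2$ is $\theta$. There are $2(h-1)$ roots with $\langle\alpha,\theta^\vee\rangle=1$. They are positive, and they fall into pairs $\{\alpha,\theta-\alpha\}$. Let $\Psi$ contain one root from each pair. By the Chevalley commutator formula,
$$\iota:\oF^h=\oF\times\oF^\Psi\rightarrow\BB(\oF),\quad (s_\theta,(s_\alpha))\mapsto u_\theta(s_\theta)\prod_{\alpha\in\Psi}u_\alpha(s_\alpha)$$
is a group homomorphism. Its image is normalised by the following elements of $\BB(\oF)$.
\begin{itemize}
\item[(a)] For $\gamma\in\oF^\times$, conjugation by $\theta^\vee(\gamma)$ multiplies $s_\theta$ by $\gamma^2$ and each $s_\alpha$ by $\gamma$.
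\item[(b)] For $\alpha\in\Psi$ and $b\in\oF$, conjugation by $u_{\theta-\alpha}(b)$ adds $n_\alpha bs_\alpha$ to $s_\theta$ and fixes the other entries. Here $n_\alpha\in\{\pm1,\pm2,\pm3\}$.
\end{itemize}

\begin{prop}\label{ann} Let $V$ be as in Theorem \ref{main}, and view it as a module over $k[\![\oF^h]\!]$ by means of $\iota$. Put $D=hd$ and $\nu=\lceil n/e\rceil$, and suppose that $p^{\nu-1}\ge 2D$. Then every element of $J=\Ann V$ has order at least $c_2\,p^\nu\nu^{-D}$, where $c_2>0$ depends only on $F$ and $h$.
\end{prop}
\begin{proof} We first choose a point. Since $p^\nu\oF\subseteq\pF^n$, the ideal $J$ contains the $p^\nu$-th power of each variable. Since $\pF^{n-1}\subseteq p^{\nu-1}\oF$, some $u_\theta(p^{\nu-1}\epsilon_i)$ acts non-trivially on $V$. So there is a variable $X$ of the first factor with $X^{p^{\nu-1}}\notin J$. Apply Lemma \ref{point} to this element, and write the resulting point as $x=(z,y)$, with $z\in\XX(C)$ and $y\in\XX(C)^\Psi$. Put
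$$\sigma=v(z),\quad\lambda=p^{\nu-1}/D\ge 2,\quad \Lambda=(c_1\log\lambda)^d\ge 1.$$
We have $\sigma\le v(X(x))<\infty$, and therefore
$$\lambda\sigma\le v_x(J)\le p^\nu v(x).$$
In particular,
\begin{equation}\label{compare}
v(y)\ge v(x)\ge\sigma/(pD).
\end{equation}

Let $\xi\in J$. The ideal $J$ is stable under the automorphisms (a) and (b). On points, (a) sends $(z,y)$ to $(\gamma^2z,\gamma y)$, and (b) adds $n_\alpha bz$ to $y_\alpha$. Put $z_1=6z$, so that $\sigma\le v(z_1)\le p\sigma$. As each $n_\alpha$ divides $6$, we obtain
$$v\bigl(\xi(\gamma^2z,\ \gamma y+(b_\alpha z_1)_{\alpha\in\Psi})\bigr)\ge\lambda\sigma,\quad\forall\gamma\in\oF^\times,\ \forall (b_\alpha)\in\oF^\Psi.$$
Fix $\gamma$ and apply Theorem \ref{small}, with the point $z_1$, to the $h-1$ components indexed by $\Psi$, one after another. At each step the other components are held fixed, so that $\xi$ is a power series over $\OO_C$ in $d$ variables. With $\rho=c_1p\sigma$, the result is
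\begin{equation}\label{fibre}
v(\xi(\gamma^2z,\gamma y+y'))\ge\lambda\sigma\Lambda^{1-h},\quad\forall\gamma\in\oF^\times,\ \forall y'\text{ with } v(y')\ge\rho.
\end{equation}

It remains to move $z$. Let $r\ge2$ be minimal with $p^r\ge c_1p^2D$, and let $\gamma\in1+p^r\oF$. By \eqref{val} and \eqref{compare} we have $v(\gamma y-y)\ge\rho$. The ball $v(y')\ge\rho$ is a subgroup, so for these $\gamma$ we may replace $\gamma y$ by $y$ in \eqref{fibre}. The squares of these $\gamma$ fill $1+2p^r\oF$. Put $z_2=2p^rz$, so that $\sigma\le v(z_2)\le p^{r+1}\sigma$. Then
$$v(\xi(z+bz_2,y+y'))\ge\lambda\sigma\Lambda^{1-h},\quad\forall b\in\oF,\ \forall y'\text{ with } v(y')\ge\rho.$$
For each fixed $y'$ we apply Theorem \ref{small} once more, with the point $z_2$. This shows that
$$v(\xi(x+x'))\ge\lambda\sigma\Lambda^{-h},\quad\forall x'\in\XX(C)^h\text{ with } v(x')\ge c_1p^{r+1}\sigma.$$
By Lemma \ref{order},
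$$\ord\xi\ge\frac{\lambda}{c_1p^{r+1}(c_1\log\lambda)^D}.$$
Since $\lambda=p^{\nu-1}/D$ and $\log\lambda\le\nu\log p$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] We may assume that $V$ is finite-dimensional. The condition $p^{\nu-1}\ge2D$ fails for only finitely many $n$, and these are covered by decreasing $c$. For the other $n$, Proposition \ref{ann} and Lemma \ref{generic} give
$$\dim_kV\ge\frac{1}{D!}\Bigl(\frac{c_2\,p^\nu}{2\nu^D}\Bigr)^D.$$
We have $n/e\le\nu\le n$ and $p^{D/e}=q^h$, so the right hand side is at least $c\,q^{hn}n^{-D^2}$. A faithful representation of $\GG(\oF/\pF^n)$ satisfies the hypothesis, because $u_\theta$ is injective on $\oF/\pF^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pgl}] The lower bound is Theorem \ref{main}. A matrix in $\GL_m(\oF/\pF^n)$ which preserves the lines spanned by the standard basis vectors and by their sum is scalar. So the permutation representation of $\PGL_m(\oF/\pF^n)$ on $\mathbf P^{m-1}(\oF/\pF^n)$ is faithful. Its dimension is
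$$\frac{q^{mn}-q^{m(n-1)}}{q^n-q^{n-1}}\le2q^{(m-1)n}.\qedhere$$
\end{proof}

\end{document}
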